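\documentclass[a4paper,12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}
\numberwithin{equation}{section}

\newcommand{\PP}{\mathbb{P}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\x}{\mathbf{x}}
\newcommand{\y}{\mathbf{y}}
\newcommand{\dd}{\mathbf{d}}
\newcommand{\q}{\mathbf{q}}
\newcommand{\eps}{\varepsilon}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}

\begin{document}

\title[The cubic Vinogradov system in eight variables]{Non-diagonal Solutions of the Cubic Vinogradov System in Eight Variables}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove an asymptotic formula, with a power saving, for the number of non-diagonal solutions of the cubic Vinogradov system in eight variables. This improves on an upper bound of Vaughan and Wooley and settles a conjecture of Tsai, Lee and Takahashi. In particular, almost all ideal Prouhet--Tarry--Escott solutions of degree three are symmetric.
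\end{abstract}

\maketitle

\section{Introduction}
\label{s1}

The Prouhet--Tarry--Escott problem asks for two different collections of integers whose first $k$ power sums agree. By Newton's identities each collection needs at least $k+1$ members, and solutions of this size are called ideal. For $k=3$ they satisfy
\begin{equation}
\label{sys}
x_1^j+x_2^j+x_3^j+x_4^j=y_1^j+y_2^j+y_3^j+y_4^j \qquad (j=1,2,3),
\end{equation}
two examples being
\begin{equation}
\label{ex}
(0,4,7,11),\ (1,2,9,10) \qquad\text{and}\qquad (90,50,45,0),\ (77,24,6,78).
\end{equation}
An integer solution $(\x,\y)$ of~\eqref{sys} is \emph{diagonal} if $\y$ is a permutation of $\x$. A non-diagonal solution is \emph{symmetric} if $\x$ and $\y$ can be reordered so that
\begin{equation}
\label{sym}
x_1+x_2=x_3+x_4=y_1+y_2=y_3+y_4,
\end{equation}
and \emph{asymmetric} otherwise. The first example in~\eqref{ex} is symmetric and the second is not. Ways of generating all solutions have long been known, see Dickson~\cite{dickson} and Choudhry~\cite{choudhry}, but they do not reveal how many there are of a given size.

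For a positive integer $P$ let $J(P)$ be the number of solutions of~\eqref{sys} in $[1,P]^8$, and write
\[
J(P)=T(P)+S(P)+A(P),
\]
where the three terms count the diagonal, symmetric and asymmetric solutions. One has $T(P)=24P^4-72P^3+O(P^2)$, and our concern is with the other two terms.

The quantity $J(P)$ is the case $s=4$, $k=3$ of Vinogradov's mean value $J_{s,k}(P)$. The main conjecture for these mean values, proved by Wooley~\cite{cubic} for $k=3$ and by Bourgain, Demeter and Guth~\cite{bdg} in general, only gives $J(P)\ll P^{4+\eps}$. Vaughan and Wooley~\cite{vw} showed that the diagonal solutions dominate $J_{k+1,k}(P)$ for every $k\geq 3$, and in the cubic case they obtained
\begin{equation}
\label{vwbound}
J(P)-T(P)\ll P^{\frac{10}{3}+\eps}.
\end{equation}
For $k=2$ much more is known, since Blomer and Br\"udern~\cite{bb} determined the two leading terms of $J_{3,2}(P)$ with a power saving in the error. To our knowledge, there has been no $k\geq 3$ for which the order of magnitude of the non-diagonal part of $J_{k+1,k}(P)$ was known.

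Tsai, Lee and Takahashi~\cite{tlt} recently counted the symmetric solutions of~\eqref{sys}. They conjectured~\cite[Conj.~6.1]{tlt} that the set of all non-diagonal solutions has the same exponent of growth, which in our notation says that
\begin{equation}
\label{conj}
J(P)-T(P)=P^{3+o(1)}.
\end{equation}
We prove this, and in fact replace~\eqref{vwbound} by an asymptotic formula.

\begin{thm}
\label{main}
There is a real constant $c_0$ such that
\[
J(P)=T(P)+\frac{192\log 2}{\pi^2}\,P^3\log P+c_0P^3+O_\eps\big(P^{\frac52+\eps}\big)
\]
for all $\eps>0$ and all positive integers $P$.
\end{thm}

Both non-diagonal main terms come from $S(P)$, whose evaluation is elementary. The difficulty lies in bounding $A(P)$. Up to translation and scaling the solutions of~\eqref{sys} form a threefold, and each of the $24$ ways of matching the $x_i$ with the $y_j$ fibres this threefold into conics. Counting points one conic at a time is familiar from work on cubic surfaces by Heath-Brown~\cite{hb97} and Sofos~\cite{sofos}, and the device of choosing the best of several fibrations for each point is taken from~\cite{hb97}. What is new here is the choice of height on the base. We regard the base as Cayley's cubic surface, which has few rational points by another theorem of Heath-Brown~\cite{cayley}. In \S\ref{s4} we use Birkhoff's theorem on doubly stochastic matrices to show that every asymmetric solution has small height on at least one of the $24$ bases.

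It is natural to ask how large $A(P)$ really is. The translates and dilates of a single asymmetric solution give $A(P)\gg P^2$. Our second result improves on this and records the upper bound behind Theorem~\ref{main}.

\begin{thm}
\label{asym}
For all $\eps>0$ and all sufficiently large $P$ we have
\[
P^2(\log P)^{15}\ll A(P)\ll_\eps P^{\frac52+\eps}.
\]
\end{thm}

In particular the proportion of non-diagonal solutions that are asymmetric is $O(P^{-1/2+\eps})$. By analogy with Manin's conjecture~\cite{fmt} we expect the lower bound to be the true order of $A(P)$, but we do not prove this.

\medskip
\textbf{Notation}: We write $|\cdot|$ for the supremum norm, $v_p$ for the $p$-adic valuation, $\omega(n)$ for the number of primes dividing $n$, and $z_+=\max(z,0)$. An integer vector is primitive if its entries have no common factor. The height of a point of $\PP^3(\Q)$ is the norm of a primitive vector representing it. Implied constants depend at most on $\eps$. We use without comment the fact that a non-zero integer $n$ has $O(|n|^\eps)$ divisors.

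\section{Fibring into conics}
\label{s2}

The \emph{width} of a solution is the difference between the largest and the smallest of its eight entries. We call a solution \emph{reduced} if the differences of its entries have no common factor. Let $N(B)$ be the number of translation classes of reduced asymmetric solutions of width at most $B$.

Every translation class of asymmetric solutions is a positive integer multiple of a unique reduced class, and a class of width $W$ has $(P-W)_+$ members in $[1,P]^8$. Hence
\begin{equation}
\label{AN}
\frac P2\sum_{g\leq P}N\Big(\frac{P}{2g}\Big)\leq A(P)\leq P\sum_{g\leq P}N\Big(\frac Pg\Big).
\end{equation}
The upper bound in Theorem~\ref{asym} will therefore follow from
\begin{equation}
\label{upper}
N(B)\ll B^{\frac32+\eps}\qquad (B\geq 1).
\end{equation}

Given a solution, put $m_{ij}=x_i-y_j$. The first part of the next lemma consists of the multiplicative relations on which~\cite{vw} is based.

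\begin{lem}
\label{rel}
Let $(\x,\y)$ be a non-diagonal solution.
\begin{enumerate}
\item[(i)] There is an integer $\kappa\neq0$ such that each column of the matrix $(m_{ij})$ has product $\kappa$ and each row has product $-\kappa$. In particular no $m_{ij}$ vanishes.
\item[(ii)] We have $m_{11}m_{22}m_{12}m_{21}=m_{33}m_{44}m_{34}m_{43}$.
\item[(iii)] If $x_i+x_j=y_k+y_l$ for some $i\neq j$ and $k\neq l$, then the solution is symmetric.
\end{enumerate}
\end{lem}

\begin{proof}
Let $F(X)=\prod_i(X-x_i)$ and $G(X)=\prod_j(X-y_j)$. By Newton's identities $F-G$ is a constant $\kappa$, which is non-zero because the solution is not diagonal. Part (i) says that $F(y_j)=\kappa$ and $G(x_i)=-\kappa$. The product of the first two rows and the product of the last two columns both equal $\kappa^2$, and cancelling the four common entries gives (ii).

For (iii) we may assume that $x_1+x_2=y_1+y_2$, so that also $x_3+x_4=y_3+y_4$. Put $F_1=(X-x_1)(X-x_2)$ and $F_2=(X-x_3)(X-x_4)$. Then $G=(F_1+\lambda_1)(F_2+\lambda_2)$ for some constants $\lambda_1,\lambda_2$, which are non-zero by (i). As $G-F$ is constant, so is $\lambda_2F_1+\lambda_1F_2$. The coefficient of $X^2$ gives $\lambda_2=-\lambda_1$, and then the coefficient of $X$ gives $x_1+x_2=x_3+x_4$.
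\end{proof}

Let $\mathcal D$ be the set of primitive $\dd\in\Z^4$ such that
\[
d_1+d_2+d_3+d_4=0,\qquad d_i\neq0,\qquad d_i+d_j\neq 0
\]
for all $i\neq j$. For an asymmetric solution and a permutation $\sigma\in S_4$, Lemma~\ref{rel} shows that $(m_{1\sigma(1)},\dots,m_{4\sigma(4)})$ is a positive integer multiple of a unique $\dd_\sigma\in\mathcal D$. The maps $(\x,\y)\mapsto\dd_\sigma$ are our $24$ fibrations.

For $\dd\in\mathcal D$ let $H(\dd)$ be the height of the point
\[
(d_1^{-1}:d_2^{-1}:d_3^{-1}:d_4^{-1})\in\PP^3(\Q).
\]
This point determines $\dd$ up to sign. It lies on Cayley's cubic surface
\[
X_2X_3X_4+X_1X_3X_4+X_1X_2X_4+X_1X_2X_3=0,
\]
and it avoids the nine lines of the surface, which are given by $X_i=X_j=0$ and by $X_i+X_j=X_k+X_l=0$ with $\{i,j,k,l\}=\{1,2,3,4\}$. Heath-Brown~\cite{cayley} proved that the number of rational points of height at most $X$ off these lines has order $X(\log X)^6$. Thus
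\begin{equation}
\label{cay}
\#\{\dd\in\mathcal D: H(\dd)\leq X\}\ll X(\log 2X)^6\qquad(X\geq1).
\end{equation}

Let $M(\dd,B)$ be the number of classes counted by $N(B)$ for which $\x-\y$ is a positive multiple of $\dd$. To deduce~\eqref{upper} from~\eqref{cay} we need a bound for $M(\dd,B)$ in terms of $H(\dd)$, and a bound for $\min_\sigma H(\dd_\sigma)$ in terms of the width. These are proved in \S\ref{s3} and \S\ref{s4}.

\section{Passing from conics to lattices}
\label{s3}

Fix $\dd\in\mathcal D$ and $B\geq1$. Applying the same permutation to the entries of $\x$, $\y$ and $\dd$ changes neither $M(\dd,B)$ nor $H(\dd)$. We may therefore assume that
\[
|d_1+d_2|=\max_{i\neq j}|d_i+d_j|,\qquad |d_1d_2|\geq|d_3d_4|.
\]
Put $g=\gcd(d_1d_2,d_3d_4)$ and
\[
a=\frac{d_1d_2}{g},\quad b=d_1+d_2,\quad c=\frac{d_3d_4}{g},\quad h=\gcd(d_1,d_2)\gcd(d_3,d_4).
\]
Then $a$ and $c$ are coprime, and $a\neq c$ because $g(a-c)=(d_1+d_3)(d_2+d_3)$. The identity $2d_i=\sum_{j\neq i}(d_i+d_j)$ gives $|\dd|\leq\frac32|b|$.

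No prime divides three of the $d_i$, so the integers $g$, $\gcd(d_1,d_2)$ and $\gcd(d_3,d_4)$ are pairwise coprime. It follows that $h\mid b$, and that $gh$ divides each of the four integers $d_1d_2d_3d_4/d_i$. These integers have modulus at most $g|a||\dd|$, whence
\begin{equation}
\label{Hab}
H(\dd)\leq\frac{3|ab|}{2h}.
\end{equation}

Consider a class counted by $M(\dd,B)$ and write $\x-\y=k\dd$ with $k\in\N$. By Lemma~\ref{rel}(ii) and the definition of the $m_{ij}$ we have
\begin{equation}
\label{conic}
a\,m_{12}m_{21}=c\,m_{34}m_{43},\qquad m_{12}+m_{21}=kb=-m_{34}-m_{43}.
\end{equation}
These equations define a conic, which we now parametrise.

\begin{lem}
\label{param}
For each class counted by $M(\dd,B)$ there are a primitive $(s,t)\in\Z^2$ with $|s|\leq B$, and $\mu\in\Q^\times$, such that
\begin{equation}
\label{par}
(m_{12},m_{21},m_{34},m_{43})=\mu\,(sr,\,ctw,\,-tr,\,-asw),\qquad kb=\mu(as^2-ct^2),
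\end{equation}
where $r=as-ct$ and $w=s-t$. A given pair $(s,t)$ arises from at most one class.
\end{lem}

\begin{proof}
Write $m_{12}=\mu_1s$ and $m_{34}=-\mu_1t$ with $\mu_1\in\N$ and $(s,t)$ primitive, so that $st\neq0$ and $|s|\leq B$. The first equation in~\eqref{conic} gives $m_{21}=\mu_2ct$ and $m_{43}=-\mu_2as$ for some $\mu_2\in\Q^\times$, and the second gives $\mu_1w=\mu_2r$. If $w=0$ then $r=0$ and so $a=c$, which is false. We obtain~\eqref{par} on taking $\mu=\mu_2/w$.

Suppose that two solutions give the same $(s,t)$. After multiplying one of them by a positive rational number, they have the same values of $k,m_{12},m_{21},m_{34},m_{43}$. Their entries $x_1,x_2,y_1,y_2$ then differ by a common amount $\tau$, and their entries $x_3,x_4,y_3,y_4$ by a common amount $\tau'$. For both solutions the quadratic equation in~\eqref{sys} reads $\sum_id_i(x_i+y_i)=0$. Hence $2b(\tau-\tau')=0$, and the solutions are translates of one another. The original solutions were reduced, so the multiplier is $1$.
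\end{proof}

The integrality of $k$ and of the $m_{ij}$ imposes congruences on $(s,t)$. Let $n$ be the numerator of $|b/\mu|$ in lowest terms.

\begin{lem}
\label{latt}
The integer $n$ divides $abc(a-c)$. The pair $(s,t)$ lies in one of at most $4^{\omega(n)}$ sublattices of $\Z^2$, which depend only on $\dd$ and $n$, and each of which has index at least $n/h$.
\end{lem}

\begin{proof}
By~\eqref{par} the denominator $\mu_0$ of $\mu$ divides $r$, $ctw$ and $asw$. It therefore divides both
\[
c(a-c)t^2=ctr-a\cdot ctw\qquad\text{and}\qquad a(a-c)s^2=asr-c\cdot asw,
\]
and so it divides $ac(a-c)$. Since $n\mid b\mu_0$, the first claim follows.

Let $p\mid n$, and put $\nu=v_p(n)$ and $i=v_p(h)$, so that $i\leq v_p(b)$. By the Chinese remainder theorem it suffices to place $(s,t)$ in one of at most four lattices, each having index a power of $p$ not less than $p^{\nu-i}$. We may assume that $\nu>i$. We have $v_p(\mu)=v_p(b)-\nu$, and both $\mu r$ and $k$ are integers. Thus
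\begin{equation}
\label{cong}
v_p(as-ct)\geq\nu-v_p(b),\qquad v_p(as^2-ct^2)\geq\nu.
\end{equation}
If $v_p(b)=i$, then the first condition defines a lattice of index $p^{\nu-i}$, because $a$ and $c$ are coprime.

Now suppose that $v_p(b)>i$. Then $p$ divides $d_1+d_2$ and $d_3+d_4$, so by primitivity it cannot divide both $d_1d_2$ and $d_3d_4$. We treat the case $p\nmid d_3d_4$; in the other case one interchanges $(a,s)$ and $(c,t)$. Here $i=\min(v_p(d_1),v_p(d_2))<v_p(d_1+d_2)$, which forces $v_p(d_1)=v_p(d_2)=i$. Hence $v_p(a)=2i$ and $v_p(c)=0$.

If $\nu\leq2i$, the second condition in~\eqref{cong} gives $p^{\lceil\nu/2\rceil}\mid t$, and $\lceil\nu/2\rceil\geq\nu-i$ as required. If $\nu>2i$, it gives $t=p^it'$ with
\[
ap^{-2i}s^2\equiv ct'^2 \pmod{p^{\nu-2i}}.
\]
Since $(s,t)$ is primitive we must have $p\nmid s$. Therefore $t'\equiv\rho s\pmod{p^{\nu-2i}}$, where $\rho$ is one of the at most four square roots of the unit $ap^{-2i}c^{-1}$. For each $\rho$ the resulting condition $t\equiv p^i\rho s\pmod{p^{\nu-i}}$ defines a lattice of index $p^{\nu-i}$.
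\end{proof}

\begin{lem}
\label{fibre}
Uniformly for $\dd\in\mathcal D$ and $B\geq1$ we have
\[
M(\dd,B)\ll B^\eps\Big(1+\frac{B}{H(\dd)}\Big).
\]
\end{lem}

\begin{proof}
We may assume that $|\dd|\leq B$, since otherwise $M(\dd,B)=0$. By Lemma~\ref{latt} there are then $O(B^\eps)$ choices for $n$ and for the lattice $\Gamma$ containing $(s,t)$. Fix one of them. From $|\mu|\geq|b|/n$ and $0<|m_{43}|\leq B$ we get
\[
1\leq|sw|\leq\frac{Bn}{|ab|}.
\]
We divide the range $1\leq |s|\leq B$ into dyadic intervals. As $(s,t)\mapsto(s,w)$ is unimodular, this places $(s,t)$ in one of $O(\log 2B)$ parallelograms $K$, each centred at the origin and of area $O(Bn/|ab|)$.

If $K\cap\Gamma$ lies on a line, then it contains at most two primitive vectors. Otherwise the standard lattice point bound gives $\#(K\cap\Gamma)\ll\operatorname{area}(K)/[\Z^2:\Gamma]$. In either case there are $O(1+Bh/|ab|)$ possibilities for $(s,t)$. The result follows from~\eqref{Hab} and Lemma~\ref{param}.
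\end{proof}

\section{Choosing the fibration}
\label{s4}

A single height $H(\dd_\sigma)$ is only trivially bounded by the cube of the width. We now show that the geometric mean of all $24$ heights is much smaller.

\begin{lem}
\label{birk}
Let $(e_{ij})$ be a $4\times4$ matrix of non-negative real numbers in which every row and every column has sum $L$. Then
\[
\sum_{\sigma\in S_4}\max_i e_{i\sigma(i)}\leq15L.
\]
\end{lem}

\begin{proof}
We may assume that $L=1$. By Birkhoff's theorem~\cite{birkhoff} the matrix is then a convex combination of permutation matrices. The left side is a convex function of the matrix, so it suffices to consider the matrix of a permutation $\tau$. In that case the left side counts the $\sigma$ that agree with $\tau$ in at least one place. There are $9$ derangements in $S_4$, so this number is $24-9=15$.
\end{proof}

\begin{lem}
\label{choice}
Every asymmetric solution of width at most $B$ satisfies
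\[
\prod_{\sigma\in S_4}H(\dd_\sigma)\leq B^{36}.
\]
In particular $H(\dd_\sigma)\leq B^{3/2}$ for some $\sigma$.
\end{lem}

\begin{proof}
Let $\ell$ be the least common multiple of the four integers $m_{i\sigma(i)}$. The vector with entries $\ell/m_{i\sigma(i)}$ is primitive, so $H(\dd_\sigma)=\ell\max_i|m_{i\sigma(i)}|^{-1}$. That is,
\[
\log H(\dd_\sigma)=-\log B+\max_i\log\frac{B}{|m_{i\sigma(i)}|}+\sum_p\max_iv_p(m_{i\sigma(i)})\log p.
\]
By Lemma~\ref{rel}(i), Lemma~\ref{birk} applies to the matrix $(\log(B/|m_{ij}|))$ with $L=4\log B-\log|\kappa|$. It also applies to $(v_p(m_{ij}))$ with $L=v_p(\kappa)$, for each prime $p$. Summing over $\sigma$ we obtain
\[
\sum_\sigma\log H(\dd_\sigma)\leq-24\log B+15(4\log B-\log|\kappa|)+15\log|\kappa|=36\log B. \qedhere
\]
\end{proof}

\section{Estimation of the symmetric solutions}
\label{s5}

The symmetric solutions are the subject of~\cite{tlt}, and we claim no novelty for the leading term of $S(P)$. We give a full treatment because we need the secondary term and a power saving. For $\xi\in(\Z/2\Z)^4$ and $X>0$ let
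\[
W_\xi(X)=\sum_{\substack{0<i<j,\ 0<k<l\\ (i,j,k,l)\equiv\xi\ (\mathrm{mod}\ 2)}}(X-ik-jl)_+ .
\]

\begin{lem}
\label{hyp}
There are constants $c_\xi$ such that, for all $X>0$,
\[
W_\xi(X)=\frac{\log2}{96}X^3\log X+c_\xi X^3+O\big(X^{\frac52}\big).
\]
\end{lem}

\begin{proof}
For $X<1$ the sum vanishes and the claim is trivial. Let $X\geq1$ and $Y=X^{1/2}$. Each non-zero term has $j\leq Y$ or $l\leq Y$.

Fix $k<l\leq Y$. On the sector $0<u<v$ the function $(X-uk-vl)_+$ is supported in $v\leq X/l$, is at most $X$, and has Lipschitz constant $O(l)$. Its integral over the sector is $X^3/(6l(k+l))$. Comparing with integrals over squares of side $2$, we find that the sum over $i$ and $j$ equals
\[
\frac{X^3}{24\,l(k+l)}+O\Big(\frac{X^2}{l}\Big).
\]
The sum of $1/(k+l)$ over the $k<l$ of given parity is $\frac12\log2+O(1/l)$. Summing over the $l\leq Y$ of given parity, we see that these terms contribute
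\[
\frac{\log2}{96}X^3\log Y+c'_\xi X^3+O\big(X^{\frac52}\big)
\]
for some constant $c'_\xi$. The terms with $j\leq Y$ contribute an expression of the same shape.

It remains to subtract the terms with $j,l\leq Y$. On this region the summand is at most $X$ and has Lipschitz constant $O(Y)$. The sum is therefore $\frac1{16}$ of the corresponding integral, with an error $O(Y^5+XY^3)=O(X^{5/2})$. By homogeneity the integral is a constant multiple of $X^3$.
\end{proof}

\begin{lem}
\label{symm}
There is a constant $c_0$ such that
\[
S(P)=\frac{192\log2}{\pi^2}P^3\log P+c_0P^3+O\big(P^{\frac52}\big).
\]
\end{lem}

\begin{proof}
Let $S_0(P)$ count the non-diagonal solutions in $[1,P]^8$ that satisfy~\eqref{sym} without reordering. These have the form
\begin{align*}
2\x&=(m+u_1,\,m-u_1,\,m+u_2,\,m-u_2),\\
2\y&=(m+v_1,\,m-v_1,\,m+v_2,\,m-v_2),
\end{align*}
where $m,u_1,u_2,v_1,v_2$ are integers of the same parity with
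\[
u_1^2+u_2^2=v_1^2+v_2^2,\qquad\{|u_1|,|u_2|\}\neq\{|v_1|,|v_2|\}.
\]
Given $u_1,u_2,v_1,v_2$, with largest modulus $U$, there are $(P-U)_+$ choices for $m$.

Four indices can be split into two pairs in three ways. If $\x$ or $\y$ has more than one splitting into pairs of equal sum, then $|u_1|=|u_2|$ or $|v_1|=|v_2|$. This happens for $O(P^{2+\eps})$ solutions, since a positive integer $n$ has $O(n^\eps)$ representations as a sum of two squares. Hence
\[
S(P)=9S_0(P)+O(P^{2+\eps}).
\]

If $|u_1|=U$, then $|u_2|<|v_1|,|v_2|<U$, because the solution is not diagonal. Thus exactly one of the four variables has modulus $U$, and the two variables on the other side of the equation are non-zero. Allowing for four positions and three signs, we see that $S_0(P)$ is $32$ times the contribution from $u_1=U$ and $v_1,v_2>0$. In that case
\[
\frac{u_1-v_1}2\cdot\frac{u_1+v_1}2=\frac{v_2-u_2}2\cdot\frac{v_2+u_2}2,
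\]
and all four factors are positive integers. In the order displayed, they can be written uniquely as $ik$, $jl$, $il$, $jk$ with $i,j,k,l\in\N$ and $\gcd(k,l)=1$. Then
\[
u_1=ik+jl,\qquad v_1=jl-ik,\qquad u_1-v_2=(j-i)(l-k).
\]
The inequalities $v_1>0$ and $u_1>v_2$ together amount to $i<j$ and $k<l$. The parity condition says that $(j-i)(l-k)$ is even. Removing the coprimality condition by M\"obius inversion, we obtain
\[
S_0(P)=32\sum_{e=1}^\infty\mu(e)\,e\sum_{\xi\in\Xi_e}W_\xi(P/e).
\]
Here $\Xi_e$ consists of all $16$ classes when $e$ is even, and of the $12$ classes with $(j-i)(l-k)$ even when $e$ is odd.

We insert Lemma~\ref{hyp}. All the resulting series converge absolutely, and the error terms contribute $O(P^{5/2})$. The sums of $\mu(e)/e^2$ over odd and even $e$ are $8/\pi^2$ and $-2/\pi^2$. The coefficient of $P^3\log P$ in $S(P)$ is therefore
\[
9\cdot32\cdot\frac{\log2}{96}\cdot\frac{12\cdot8-16\cdot2}{\pi^2}=\frac{192\log2}{\pi^2}. \qedhere
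\]
\end{proof}

\section{Proof of Theorem~\ref{main}}
\label{s6}

Permuting the entries of $\y$ permutes the classes counted by $N(B)$. Lemmas~\ref{choice} and~\ref{fibre} therefore give
\[
N(B)\leq24\sum_{\substack{\dd\in\mathcal D\\ H(\dd)\leq B^{3/2}}}M(\dd,B)
\ll B^\eps\sum_{\substack{\dd\in\mathcal D\\ H(\dd)\leq B^{3/2}}}\Big(1+\frac{B}{H(\dd)}\Big).
\]
By~\eqref{cay} and partial summation, the last sum is
\[
\ll B^{\frac32}(\log2B)^6+B(\log2B)^7.
\]
This proves~\eqref{upper}, and then~\eqref{AN} yields
\begin{equation}
\label{Aupper}
A(P)\ll P^{\frac52+\eps}.
\end{equation}
Theorem~\ref{main} follows from~\eqref{Aupper} and Lemma~\ref{symm}.

\section{Proof of Theorem~\ref{asym}}
\label{s7}

The upper bound is~\eqref{Aupper}. For the lower bound it suffices to show that
\begin{equation}
\label{lower}
N(B)\gg B(\log B)^{14}
\end{equation}
for large $B$, since the terms with $g\leq P^{1/2}$ on the left of~\eqref{AN} then contribute $\gg P^2(\log P)^{15}$. We parametrise all the conics at once and count parameters for which a common factor can be removed. As in~\cite[\S3]{cayley}, only common factors up to a small power of $B$ are needed.

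Given $(d_1,d_2,d_3)$ and $(s,t)$, put
\[
d_4=-d_1-d_2-d_3,\qquad b=d_1+d_2,\qquad D=d_1d_2,\qquad E=d_3d_4,
\]
and
\[
\alpha=Ds^2-2Est+Et^2,\quad\beta=Ds^2-2Dst+Et^2,\quad\gamma=Ds^2-Et^2.
\]
We have
\begin{equation}
\label{fact}
\begin{aligned}
\gamma+\alpha&=2s(Ds-Et),&\qquad\gamma-\alpha&=2Et(s-t),\\
\gamma-\beta&=2t(Ds-Et),&\gamma+\beta&=2Ds(s-t),
\end{aligned}
\end{equation}
and hence $D(\alpha^2-\gamma^2)=E(\beta^2-\gamma^2)$. Define forms of bidegree $(3,2)$ by
\begin{equation}
\label{sol}
\mathbf u=(d_2\alpha,\,-d_1\alpha,\,-d_4\beta,\,d_3\beta),\qquad\x=\mathbf u+\gamma\dd,\qquad\y=\mathbf u-\gamma\dd.
\end{equation}
Then $\sum d_i=\sum d_iu_i=0$ and
\[
3\sum d_iu_i^2+\gamma^2\sum d_i^3=3b(D\alpha^2-E\beta^2)-3b(D-E)\gamma^2=0,
\]
so $(\x,\y)$ satisfies~\eqref{sys}.

At $(d_1,d_2,d_3)=(1,2,3)$ and $(s,t)=(2,1)$ we obtain
\[
\x=(150,-10,-30,-210),\qquad\y=(98,-114,-186,102),
\]
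which is the second example in~\eqref{ex} up to translation and scaling. Fix small open balls $\mathcal U$ around $(1,2,3)$ and $\mathcal V$ around $(2,1)$, contained in the positive orthants, with the following properties. The dilates $2^i\mathcal U$ are pairwise disjoint, and so are the dilates $2^j\mathcal V$. On $\mathcal U\times\mathcal V$ we have $b\gamma(Ds-Et)\neq0$, no entry of $\x$ equals an entry of $\y$, and $\x$ cannot be split into two pairs of equal sum.

For $i,j\in\N$ let $\mathcal Z_{ij}$ be the set of pairs of primitive vectors in $2^i\mathcal U\times2^j\mathcal V$. Each $z\in\bigcup\mathcal Z_{ij}$ gives an asymmetric solution, and hence a reduced class. Distinct $z$ give distinct reduced classes. Indeed, $\x-\y=2\gamma\dd$ determines $\dd$, the relations $u_1-u_2=b\alpha$ and $u_3-u_4=b\beta$ then determine $(\alpha:\beta:\gamma)$, and~\eqref{fact} determines $(s:t)$.

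Consider the following subvarieties of $\PP^2\times\PP^1$, in which $k\in\{1,2\}$ and $l\in\{3,4\}$:
\[
\begin{array}{rlrl}
Z_1,\dots,Z_4: & d_k=d_l=0, & \quad Z_{11}: & d_1+d_2=d_1s-d_3t=0,\\
Z_5,Z_6: & d_k=t=0, & Z_{12}: & d_1=d_2=t=0,\\
Z_7,Z_8: & d_l=s=0, & Z_{13}: & d_3=d_4=s=0.\\
Z_9,Z_{10}: & d_k+d_3=s-t=0, & &
\end{array}
\]
Over any field $\F_p$, the first four are fibres over distinct points of $\PP^2$, the next seven project isomorphically onto distinct lines in $\PP^2$, and the last two are distinct points. So $Z_\nu$ has $p+1$ points for $\nu\leq11$, and any two of the $Z_\nu$ share at most one point. Put $e_\nu=1$ for $\nu\leq11$ and $e_{12}=e_{13}=2$.

\begin{lem}
\label{gain}
If $z\in\mathcal Z_{ij}$ reduces modulo $p$ to a point of $Z_\nu$, then the eight entries of the solution~\eqref{sol} are congruent to one another modulo $p^{e_\nu}$.
\end{lem}

\begin{proof}
For $\nu\leq8$ it is immediate that $p$ divides $\alpha$, $\beta$ and $\gamma$. The same holds for $\nu=9,10$, since then $D\equiv E$ and $s\equiv t$ modulo $p$. For $\nu=11$ we have $d_2\equiv-d_1$ and $d_4\equiv-d_3$. Hence $\gamma\equiv0$, $u_1\equiv u_2$, $u_3\equiv u_4$ and
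\[
u_4-u_2=d_1\alpha+d_3\beta\equiv-(d_1+d_3)(d_1s-d_3t)^2\equiv0\pmod p.
\]
For $\nu=12$ we see that $p^2$ divides $\beta$ and $\gamma$, while $p$ divides $\alpha$, $d_1$ and $d_2$. For $\nu=13$ we see that $p^2$ divides $\alpha$ and $\gamma$, while $p$ divides $\beta$, $d_3$ and $d_4$. In these two cases every entry is divisible by $p^2$.
\end{proof}

\begin{lem}
\label{equi}
Let $B$ be large, let $2^i,2^j\geq B^{1/10}$, and let $n\leq B^{1/100}$ be squarefree. For each $p\mid n$ let $Y_p\subset\PP^2(\F_p)\times\PP^1(\F_p)$. The number of $z\in\mathcal Z_{ij}$ that reduce into $Y_p$ for all $p\mid n$ is
\[
\asymp 2^{3i+2j}\prod_{p\mid n}\frac{\#Y_p}{(p^2+p+1)(p+1)}.
\]
\end{lem}

\begin{proof}
Let $(\mathcal W,m,X)$ be $(\mathcal U,3,2^i)$ or $(\mathcal V,2,2^j)$. Fix a class in $(\Z/n\Z)^m$ that is non-zero modulo each $p\mid n$. By M\"obius inversion, the number of primitive vectors of $X\mathcal W$ in this class is
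\[
\sum_{\substack{e\ll X\\ \gcd(e,n)=1}}\mu(e)\Big(\frac{\operatorname{vol}(\mathcal W)X^m}{(en)^m}+O\Big(\frac{X^{m-1}}{e^{m-1}}\Big)\Big)\asymp\frac{X^m}{n^m},
\]
because the error terms total $O(X^{m-1}\log X)$ and $n\leq X^{1/10}$. Each point of $\PP^{m-1}(\Z/n\Z)$ corresponds to $\phi(n)$ such classes, and $n^m/\phi(n)\asymp\#\PP^{m-1}(\Z/n\Z)$. The lemma follows on multiplying the two counts and summing over the points of $\prod_pY_p$.
\end{proof}

Let $\q=(q_1,\dots,q_{13})$ run over the elements of $\N^{13}$ for which $q_1\cdots q_{13}$ is squarefree and at most $B^{1/200}$, and put $Q=\prod_\nu q_\nu^{e_\nu}$. There are $\asymp\log B$ pairs $(i,j)$ with
\begin{equation}
\label{range}
2^i,2^j\geq B^{\frac1{10}},\qquad\tfrac14BQ<2^{3i+2j}\leq BQ.
\end{equation}
Let $\mathcal S(\q)$ be the set of $z$ that lie in $\mathcal Z_{ij}$ for one of these pairs and reduce into $Z_\nu$ modulo $p$ whenever $p\mid q_\nu$. By Lemma~\ref{gain}, the reduced class attached to such a $z$ has width $O(2^{3i+2j}/Q)=O(B)$. The Cauchy--Schwarz inequality now gives
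\begin{equation}
\label{cs}
N(CB)\geq\#\bigcup_\q\mathcal S(\q)\geq\frac{\big(\sum_\q\#\mathcal S(\q)\big)^2}{\sum_{\q,\q'}\#\big(\mathcal S(\q)\cap\mathcal S(\q')\big)}
\end{equation}
for some absolute constant $C$.

To estimate the numerator, put
\[
\theta_p=\sum_{\nu=1}^{13}\frac{p^{e_\nu}\#Z_\nu(\F_p)}{(p^2+p+1)(p+1)}=\frac{13}{p}+O\Big(\frac1{p^2}\Big).
\]
Lemma~\ref{equi} and the standard estimate for logarithmic means of multiplicative functions show that
\begin{equation}
\label{first}
\sum_\q\#\mathcal S(\q)\gg B\log B\sum_{n\leq B^{1/200}}\mu^2(n)\prod_{p\mid n}\theta_p\gg B(\log B)^{14}.
\end{equation}

For the denominator, note that the sets $\mathcal Z_{ij}$ are disjoint. A point of $\mathcal S(\q)\cap\mathcal S(\q')$ therefore lies in a set $\mathcal Z_{ij}$ for which~\eqref{range} holds with both $Q$ and $Q'$, so that $2^{3i+2j}\leq B(QQ')^{1/2}$. We apply Lemma~\ref{equi}, insert this inequality, and bound the sum over $\q$ and $\q'$ by an Euler product. A prime $p$ can occur in three ways.
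\begin{itemize}
\item It divides $q_\nu$ and $q'_\nu$ for the same $\nu$. These cases contribute $\theta_p$ in total.
\item It divides the $\nu$-th entry of one tuple and no entry of the other. This contributes $O(p^{e_\nu/2}p^{-1-e_\nu})=O(p^{-3/2})$.
\item It divides $q_\nu$ and $q'_{\nu'}$ with $\nu\neq\nu'$. Then $Z_\nu\cap Z_{\nu'}$ has at most one point, and has none if $e_\nu=e_{\nu'}=2$. This contributes $O(p^{3/2}p^{-3})=O(p^{-3/2})$.
\end{itemize}
Consequently
\[
\sum_{\q,\q'}\#\big(\mathcal S(\q)\cap\mathcal S(\q')\big)\ll B\log B\prod_{p\leq B}\big(1+\theta_p+O(p^{-\frac32})\big)\ll B(\log B)^{14}.
\]
Together with~\eqref{cs} and~\eqref{first} this gives~\eqref{lower}, and completes the proof of Theorem~\ref{asym}.

\end{document}
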